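\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Diff}{Diff}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\Id{\mathrm{Id}}
\def\tL{\widetilde\Lambda}

\begin{document}
\begin{center}
{\Large\bf The Lyapunov spectra of small perturbations\\ of a conservative diffeomorphism}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For an arbitrary volume preserving $C^1$ diffeomorphism $f$, we determine all the limits of Lyapunov spectra of its $C^1$ perturbations. They are the vectors majorized by the integrated spectrum of $f$ which have the same sum along each bundle of its finest dominated splitting. Each of them is approached by ergodic perturbations with simple spectrum. When $f$ has no dominated splitting, every strictly majorized vector is attained exactly. We deduce a characterization of the continuity points of the spectrum. We also show that ergodic diffeomorphisms with distinct nonzero exponents are dense on every closed connected manifold of dimension at least two.
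\end{abstract}

\section{Introduction}

How much can the Lyapunov exponents of a conservative system be changed by a small perturbation? Shub and Wilkinson \cite{SW} and Baraviera and Bonatti \cite{BB} moved center exponents away from zero. Liang, Sun and Yang \cite{LSY} made every integrated exponent of a partially hyperbolic diffeomorphism nonzero. They also asked whether diffeomorphisms with simple spectrum are dense, as is the case for bounded measurable cocycles \cite{AC}. Without partial hyperbolicity, Liang and Y.~Yang \cite{LY} obtained nonzero exponents on a set of positive volume.

In the opposite direction, Bochi \cite{B} and Bochi and Viana \cite{BV} showed that exponents can be pushed together when domination fails. The resulting generic theory is now well understood. A $C^1$ generic conservative diffeomorphism has only zero exponents or is nonuniformly Anosov \cite{AB,ACW}. Tang and Li \cite{TL} have recently proved that it is ergodic, and a stable form of the dichotomy is announced in \cite{RH}. A generic diffeomorphism, however, is a continuity point of the spectrum, so these theorems do not say which spectra occur near a given map.

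We answer this question for every conservative diffeomorphism, with no genericity, ergodicity or hyperbolicity assumption.

Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $\omega$ be a smooth volume of total mass one. Let $\Diff^1_\omega(M)$ be the space of $C^1$ diffeomorphisms preserving $\omega$, with the $C^1$ topology. For $f$ in this space, let $\lambda_1(f,x)\ge\dots\ge\lambda_d(f,x)$ be the Lyapunov exponents. The {\bf integrated spectrum} of $f$ is
$$L(f)=(L_1(f),\dots,L_d(f)),\qquad L_j(f)=\int_M\lambda_j(f,x)\,d\omega(x).$$
It lies in the cone $\mathcal W=\{\xi\in\R^d:\xi_1\ge\dots\ge\xi_d,\ \sum\xi_i=0\}$. If $f$ is ergodic, $L(f)$ is the spectrum at almost every point, and we call it {\em simple} when its entries are distinct. Write
$$\hat\xi_j=\xi_1+\dots+\xi_j,\qquad \Lambda_j(f)=L_1(f)+\dots+L_j(f).$$

A continuous invariant splitting $TM=E\oplus F$ is {\em dominated of index $p$} if $\dim E=p$ and there is $n$ such that $\|Df^nv\|\ge2\|Df^nw\|$ for all $x\in M$ and all unit vectors $v\in E_x$, $w\in F_x$. Let $I(f)\subset\{1,\dots,d-1\}$ be the set of indices of such splittings. It cuts $\{1,\dots,d\}$ into intervals, called {\em blocks}, one for each bundle of the finest dominated splitting. Consider the convex polytope
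$$\mathcal P(f)=\{\xi\in\mathcal W:\ \hat\xi_j\le\Lambda_j(f)\text{ for all }j,\text{ with equality for }j\in I(f)\}.$$

\begin{Thm}\label{t.main}
Let $f\in\Diff^1_\omega(M)$ and $\xi\in\R^d$. The following are equivalent.
\begin{itemize}
\item[(i)] There are $g_n\to f$ in $\Diff^1_\omega(M)$ with $L(g_n)\to\xi$.
\item[(ii)] There are ergodic $g_n\to f$ in $\Diff^1_\omega(M)$ with simple spectrum and $L(g_n)\to\xi$.
\item[(iii)] $\xi\in\mathcal P(f)$.
\end{itemize}
\end{Thm}

The closest earlier result, and the model for this statement, is the theorem of Bochi and Bonatti \cite{BoBo} on the spectra of long periodic orbits. Majorization also governs the smooth deformations of Bochi, Katok and Rodriguez Hertz \cite{BKR}, which concern Anosov maps with a dominated splitting into lines.

Only splittings over the whole manifold enter Theorem \ref{t.main}. Domination on a proper invariant subset imposes no constraint, even if that subset has positive volume. This sharpens the necessary condition for continuity in \cite{BV} to a criterion.

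\begin{Cor}\label{c.cont}
The map $L$ is continuous at $f$ if and only if, for every $p\in\{1,\dots,d-1\}\setminus I(f)$, one has $\lambda_p(f,x)=\lambda_{p+1}(f,x)$ almost everywhere.
\end{Cor}

The second theorem prescribes exponents exactly.

\begin{Thm}\label{t.exact}
Let $\mathcal U$ be a neighborhood of $f$ in $\Diff^1_\omega(M)$.
\begin{itemize}
\item[(a)] Let $\xi\in\mathcal P(f)$ satisfy $\hat\xi_p<\Lambda_p(f)$ for all $p\in\{1,\dots,d-1\}\setminus I(f)$. Then there is an ergodic $g\in\mathcal U$ such that $L(g)-\xi$ is constant on each block. In particular, $L(g)=\xi$ if $I(f)=\emptyset$.
\item[(b)] If $I(f)=\emptyset$, every sufficiently small $\xi\in\mathcal W$ is the spectrum of an ergodic element of $\mathcal U$.
\end{itemize}
\end{Thm}

Finally, both problems considered in \cite{LSY} can be solved at once, almost everywhere and without partial hyperbolicity.

\begin{Thm}\label{t.dense}
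The ergodic diffeomorphisms with $d$ distinct nonzero Lyapunov exponents are dense in $\Diff^1_\omega(M)$.
\end{Thm}

The main difficulty is to bound exponents from below. Unlike a perturbation of a cocycle or along a periodic orbit, our perturbations change almost every orbit. They also have transition regions where the derivative is not prescribed, and rare visits to these regions may cancel all the previous growth.

We cut orbits into long pieces and insert small random matrices at the cuts. In expectation the growth of the pieces then adds up. Rapidly oscillating shears imitate these matrices for any finite time, and repeating this at longer and longer times gives a single ergodic diffeomorphism. With this tool we can create a cancellation in one exterior power and prevent it in all the others.

The diffeomorphisms obtained are $C^1$ limits. We make no claim about their further smoothness or their entropy, and the corresponding problems in the $C^r$ topology, $r>1$, are not settled here.

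\section{Proof of Theorem \ref{t.main}}

Choose a Riemannian metric with volume $\omega$ and embed $M$ isometrically in a Euclidean space. Extend $Df(x)$ by zero on the normal space, and put
$$d_0(f,g)=\sup_x|f(x)-g(x)|,\qquad d_1(f,g)=\sup_x\|Df(x)-Dg(x)\|.$$
The metric $d_0+d_1$ is complete on $\Diff^1_\omega(M)$: a limit map has Jacobian of modulus one, so it is a covering with one sheet.

Let $A$ be a linear map between $d$-dimensional Euclidean spaces, with $|\det A|=1$ and singular values $\sigma_1\ge\dots\ge\sigma_d$. Put
$$\ell_j(A)=\log\|\wedge^jA\|,\qquad \Delta_p=2\ell_p-\ell_{p-1}-\ell_{p+1}=\log(\sigma_p/\sigma_{p+1})\ge0 .$$
Then $\ell_0=\ell_d=0$, $0\le\ell_j(A)\le d\log\|A\|$, and each $\ell_j$ is subadditive under composition. We have
$$\Lambda_j(f)=\lim_n\Lambda_j^n(f)=\inf_n\Lambda_j^n(f),\qquad \Lambda^n_j(f)=\frac1n\int\ell_j(Df^n)\,d\omega.$$
In particular $\Lambda_j$ is upper semicontinuous. Inequalities with an unspecified index $j$ are meant for all $j$.

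We use the following three results.

\begin{Lem}[Theorem 1 in \cite{TL}]\label{l.TL}
Ergodic diffeomorphisms are dense in $\Diff^1_\omega(M)$.
\end{Lem}

\begin{Lem}[Theorem A in \cite{BG}]\label{l.BG}
If there are $c>0$ and $\tau>1$ such that $(\sigma_p/\sigma_{p+1})(Df^n(x))\ge c\tau^n$ for all $x\in M$ and $n\ge1$, then $p\in I(f)$.
\end{Lem}

\begin{Lem}[Strong Rokhlin lemma, see \cite{Sh}]\label{l.R}
Let $g$ be ergodic, $\mathcal Q$ a finite measurable partition, $T\ge1$ and $\eta>0$. There is a Borel set $R$, independent of $\mathcal Q$, such that $R,\dots,g^{T-1}R$ are disjoint and have total measure greater than $1-\eta$.
\end{Lem}

The order of the quantifiers in the next observation will matter.

\begin{Rem}\label{r.finite}
Given $n,K,\eta$, there is $\gamma>0$ with the following property. For every $g$ with $\|Dg\|\le K$ there is $\beta>0$ such that $d_0(G,g)<\beta$ and $d_1(G,g)<\gamma$ imply $|\ell_j(DG^n(x))-\ell_j(Dg^n(x))|<\eta$ for all $x$.
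\end{Rem}

Indeed, if $\beta$ is small, corresponding factors of the two products differ by less than $2\gamma$.

\subsection{Products with random factors}

Let $E_{ab}$, $a\ne b$, be the matrix whose only nonzero entry is a $1$ in position $(a,b)$. By Gaussian elimination there is a finite list $Z_1,\dots,Z_m$ of such matrices for which $(t_k)\mapsto\prod_k(\Id+t_kZ_k)$ maps $\R^m$ onto $SL(d,\R)$. For $0<\delta\le1$ define the random matrix
$$J=J(s)=(\Id+\delta s_1Z_1)\cdots(\Id+\delta s_mZ_m),$$
where the $s_k$ are the cosines of independent uniform angles.

That noise prevents cancellation is known from the study of stochastic stability \cite{LeY,FGQ}. For its effect on individual gaps, compare \cite{Le,AFGQ}. The averaging operator in the proof below is a fiberwise version of the one in \cite[Lemma 2.2]{TL}.

\begin{Lem}\label{l.noise}
There are $C_\delta,c_\delta>0$ such that the following holds. Let $D_0,\dots,D_k$ be matrices of determinant $\pm1$, let $J_1,\dots,J_k$ be independent copies of $J$, and let $P=D_kJ_k\cdots D_1J_1D_0$. Then, for $0<p<d$,
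$$\Big|\E\,\ell_j(P)-\sum_{i=0}^k\ell_j(D_i)\Big|\le C_\delta k,\qquad \E\,\Delta_p(P)\ge c_\delta k-C_\delta.$$
\end{Lem}

\begin{proof}
For unit vectors $u,v\in\wedge^j\R^d$, consider the polynomial $s\mapsto\langle u,\wedge^jJ(s)v\rangle$. It is affine in each variable, since $Z_k$ has rank one. It is nonzero, since $SL(d,\R)$ acts irreducibly on $\wedge^j\R^d$. By compactness the largest modulus of its coefficients is bounded below, uniformly in $u,v$. Jensen's formula gives
$$\E\log|a+bs_k|\ge\log\max(|a|,|b|)-\log2 .$$
Applying this to one variable after another, we find that $\E\log|\langle u,\wedge^jJv\rangle|$ is bounded below in terms of $\delta$. Taking top singular directions, we get
\begin{equation}\label{e.glue}
\begin{split}
\E\log\|\wedge^j(DJ)v\|&=\ell_j(D)+O_\delta(1),\\
\E\,\ell_j(DJD')&=\ell_j(D)+\ell_j(D')+O_\delta(1),
\end{split}
\end{equation}
uniformly in $D,D'$ and the unit vector $v$. The first assertion follows by conditioning and induction.

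For the second assertion we may assume $k\ge1$. Consider flags $F=(V_{p-1}\subset V_p\subset V_{p+1})$ with $\dim V_i=i$. Let $v_i$ be a unit vector in $\wedge^iV_i$, and put
$$a(A,F)=2\log\|\wedge^pAv_p\|-\log\|\wedge^{p-1}Av_{p-1}\|-\log\|\wedge^{p+1}Av_{p+1}\|.$$
Write $P=QJ_1D_0$. By \eqref{e.glue} and $\Delta_p(D_0)\ge0$, every flag satisfies
\begin{equation}\label{e.flag}
\E\,\Delta_p(P)\ge\E\,a(QJ_1,F)-O_\delta(1).
\end{equation}

The flags with given $V_{p-1}$ and $V_{p+1}$ form a circle $\mathcal C$, namely the projective line of the plane $V=V_{p+1}\cap V_{p-1}^\perp$. Give it the uniform probability. A matrix $A$ maps $\mathcal C$ onto another such circle, with Jacobian $e^{-a(A,F)}$. Hence
$$U_Au(F)=e^{-a(A,F)/2}u(AF)$$
preserves the seminorm $\|u\|_*=\sup_{\mathcal C}\|u\|_{L^2(\mathcal C)}$ on bounded Borel functions. Also $U_{A'A}=U_AU_{A'}$. We claim that
\begin{equation}\label{e.contr}
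\|\E\,U_Ju\|_*\le\vartheta\|u\|_*\quad\text{for some }\vartheta=\vartheta(\delta)<1.
\end{equation}

The polynomial map $s\mapsto J(s)$ is onto, so by Sard's theorem it is a submersion somewhere, and hence on a dense open set. Thus the law of $J$ dominates $c$ times Haar measure on some nonempty open set $O\subset SL(d,\R)$, with $c>0$. Fix a nonempty open set $O'$ with compact closure in $O$.

Given $\mathcal C$, let $R_\theta$ be the identity on $V^\perp$ and act on $V$ as $\mathrm{diag}(e^t,e^{-t})$ in an orthonormal basis rotated by $\theta$. Take $t>0$ so small, independently of $\mathcal C$, that $O'R_\theta\subset O$. Let $J'$ be Haar distributed on $O'$ and let $\theta$ be uniform and independent of $J'$. By invariance of Haar measure, the law of $J$ dominates $c'$ times the law of $J'R_\theta$, where $c'=c\,\mathrm{Haar}(O')$. In the angular coordinate on $\mathcal C$,
$$\E_\theta\,U_{R_\theta}w(\phi)=\int_{\mathcal C} e^{-a(R_0,\psi)/2}\,w(\phi+R_0\psi-\psi)\,d\psi .$$
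This is a weighted average of translations, so its norm on $L^2(\mathcal C)$ is at most $b=\int e^{-a(R_0,\psi)/2}d\psi$. Since $\int e^{-a(R_0,\psi)}d\psi=1$ and the integrand is not constant, $b<1$. This proves \eqref{e.contr} with $\vartheta=1-c'(1-b)$.

By independence, $\|\E\,U_{QJ_1}1\|_*\le\vartheta^k$. Jensen's inequality gives
$$\int_{\mathcal C}\E\,a(QJ_1,F)\,dF\ge2k|\log\vartheta|,$$
and \eqref{e.flag} finishes the proof.
\end{proof}

Fix a finite atlas of volume preserving charts, each extending to a neighborhood of the closure of its domain. Fix disjoint open sets $U_a$ of full total measure, each contained in a chart $\varphi_a$. For $x\in U_a$ put $J_x(s)=D\varphi_a(x)^{-1}J(s)D\varphi_a(x)$. Choose $C_1\ge1$, depending only on these data, such that $\|J_x(s)-\Id\|\le C_1\delta/2$ for $s\in[-1,1]^m$. From now on $\delta\le1/(2C_1)$.

Let $g\in\Diff^1_\omega(M)$ and let $B$ be a Borel set. In the product $Dg^n(x)$, replace $Dg(y)$ by $Dg(y)J_y(s)$ at each visit $y=g^ix\in B$, with an independent $s$ each time. Call the result $A^n(x)$, and put
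$$\tL^n_j(g,B,\delta)=\frac1n\int\E\,\ell_j(A^n(x))\,d\omega(x),\qquad \tL_j=\lim_n\tL_j^n .$$
The limit exists by subadditivity.

We call $B$ a {\em section} for $g$ if almost every forward orbit meets it. With $\tau$ the first return time to $B$, we then put
$$S_j(g,B)=\int_B\ell_j(Dg^{\tau(x)}(x))\,d\omega(x).$$

\begin{Lem}\label{l.section}
After enlarging $C_\delta$, every section $B$ for $g$ satisfies
\begin{itemize}
\item[(a)] $\Lambda_j(g)\le S_j(g,B)\le\Lambda^n_j(g)+2nd\,\omega(B)\log\|Dg\|$ for every $n$;
\item[(b)] $|\tL_j(g,B,\delta)-S_j(g,B)|\le C_\delta\,\omega(B)$;
\item[(c)] $(2\tL_p-\tL_{p-1}-\tL_{p+1})(g,B,\delta)\ge c_\delta\,\omega(B)$ for $0<p<d$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(d)] if $g$ is ergodic, then for all $T\ge1$ and $\eta>0$ there is a section $B$ with $\omega(B)\le2/T$ and $|S_j(g,B)-\Lambda^T_j(g)|<\eta$.
\end{itemize}
\end{Lem}

\begin{proof}
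Cut an orbit segment of length $N$ at its $k$ visits to $B$, and write $Dg^N(x)=D_k\cdots D_0$. The function $1_B\tau$ is integrable by Kac's formula. So, almost everywhere, $\sum\ell_j(D_i)$ differs by $o(N)$ from the Birkhoff sum of $1_B\,\ell_j(Dg^\tau)$. Birkhoff's theorem and bounded convergence give
$$\frac1N\int\sum_i\ell_j(D_i)\,d\omega\longrightarrow S_j(g,B).$$
Also $\int k\,d\omega=N\omega(B)$. Subadditivity gives the first inequality in (a). Lemma \ref{l.noise} gives (b) and (c), since the charts change each $\ell_j(D_i)$ by a bounded amount.

Next, cut a return segment into pieces of length $n$ in each of the $n$ possible ways, and average. This gives
$$\ell_j(Dg^\tau(x))\le\frac1n\sum_{0\le i<\tau}\ell_j(Dg^n(g^ix))+2nd\log\|Dg\|.$$
Integration over $B$ and Kac's formula complete (a).

For (d), apply Lemma \ref{l.R} to a partition on whose atoms all the functions $\ell_j(Dg^T)$ are nearly constant. Let $B$ be the union of $R$ and the complement of the tower. The return time is $T$ on $R$ and $1$ on the rest of $B$, whose measure is as small as we wish.
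\end{proof}

\subsection{From random products to ergodic diffeomorphisms}

We first imitate the random factors for a finite time.

\begin{Lem}\label{l.imitate}
Let $\|Dg\|<K$, let $B$ be a Borel set, and let $T\ge1$, $\eta>0$. There is an ergodic $g'\in\Diff^1_\omega(M)$ with $d_0(g',g)<\eta$, $d_1(g',g)<C_1K\delta$ and
$$|\Lambda^n_j(g')-\tL^n_j(g,B,\delta)|<\eta\qquad\text{for all }n\le T.$$
\end{Lem}

\begin{proof}
For a bounded Borel function $\phi$, the map $g\mapsto\phi\circ g^i$ is continuous from $\Diff^1_\omega(M)$ to $L^1$. Hence $\tL^n_j$ is continuous in $g$. By Lemma \ref{l.TL} we may assume that $g$ is ergodic, so that almost no point is periodic.

By Vitali's theorem, $B$ is approximated in measure by a finite union of disjoint closed coordinate cubes, each contained in some $U_a$ and disjoint from its own first $T$ images. Choose a smooth function $\chi:M\to[0,1]$, supported in the interiors of the cubes and equal to $1_B$ outside a set of small measure. Inserting $J_y(\chi(y)s)$ at every point $y$, instead of $J_y(s)$ on $B$, changes the numbers $\tL^n_j$, $n\le T$, as little as we wish.

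Fix a cube and an index $k$, and write $Z_k=E_{ab}$. For $\rho>0$ put, in the coordinates of the cube,
$$\psi(z)=-\delta\rho^2\chi(z)\cos(z_b/\rho),\qquad X=\partial_b\psi\,e_a-\partial_a\psi\,e_b .$$
The field $X$ is divergence free. We have $X=O(\rho)$, its $b$-th component is $O(\rho^2)$, and $DX=\delta\chi\cos(z_b/\rho)Z_k+O(\rho)$. Its time-one map $h$ is therefore conservative, supported in the cube, and satisfies
\begin{equation}\label{e.shear}
h(z)=z+O(\rho),\qquad Dh(z)=\Id+\delta\chi(z)\cos(z_b/\rho)Z_k+O(\rho).
\end{equation}
In each cube compose the $m$ maps so obtained, in the order of the factors of $J$. Let $g'$ be $g$ preceded by all these compositions. Each pair (cube, $k$) has its own scale; enumerate the scales as $\rho_1,\dots,\rho_q$.

If all the scales are small, then $d_0(g',g)$ is small and $d_1(g',g)\le C_1K\delta/2+o(1)$. Moreover, an orbit segment of length $T$ visits each cube at most once, and this remains true if some of the shears are omitted.

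For $0\le i\le q$ consider the following intermediate system. The first $i$ shears are applied as diffeomorphisms. Each remaining shear moves no point, but contributes its random factor $\Id+\delta\chi s_kZ_k$ to the derivative. Let $F_i$ be the mean of $\ell_j/n$ for products of length $n$ in this system. Then $F_0$ is the modified $\tL^n_j$, and $F_q=\Lambda^n_j(g')$. We claim that $F_i\to F_{i-1}$ as $\rho_i\to0$, with $\rho_1,\dots,\rho_{i-1}$ fixed.

Orbit segments which miss the cube of the $i$-th shear contribute equally to both. Consider those which visit it at a given time. The point $z$ at which this shear is applied does not depend on $\rho_i$, because the shear has not been used earlier. It is a volume preserving function of the initial point. As $\rho_i\to0$, all the other factors of the product converge uniformly to those of system $i-1$. By \eqref{e.shear}, the contribution of these segments is
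$$\int\Psi\big(z,\cos(z_b/\rho_i)\big)\,dz+o(1),$$
where the integral is over the cube and $\Psi$ is continuous and independent of $\rho_i$. By the Riemann--Lebesgue lemma this tends to $\int\E\,\Psi(z,s_k)\,dz$, which is their contribution to $F_{i-1}$. This proves the claim.

Choose $\rho_1,\dots,\rho_q$ successively, for all $j$ and $n\le T$ at once. The required inequalities are open in $g'$, so Lemma \ref{l.TL} allows us to make $g'$ ergodic.
\end{proof}

The next proposition passes to infinite time.

\begin{Prop}\label{p.real}
Let $\|Dg\|<K$, let $B$ be a section for $g$, and let $\beta>0$. There is an ergodic $G\in\Diff^1_\omega(M)$ with simple spectrum such that $d_0(G,g)<\beta$, $d_1(G,g)\le2C_1K\delta$ and
$$|\Lambda_j(G)-S_j(g,B)|\le2C_\delta\,\omega(B).$$
\end{Prop}

\begin{proof}
Put $(g_0,B_0,\delta_0)=(g,B,\delta)$ and $a_j^0=\tL_j(g,B,\delta)$. By Lemma \ref{l.section}(b),(c) it is enough to obtain $|\Lambda_j(G)-a^0_j|\le8\eta$ for an arbitrary $\eta>0$. Let $\eta_k=2^{-k}\eta$.

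Fix $n$ with $\tL^n_j(g,B,\delta)<a^0_j+\eta$. Let $\gamma$ be given by Remark \ref{r.finite} for $n,2K,\eta$. Choose positive numbers $\delta_k$, $k\ge1$, with
$$2C_1K\sum_{k\ge1}\delta_k<\min(C_1K\delta,\gamma).$$
This will keep $\|Dg_k\|<2K$ throughout.

Suppose $g_k$ and $B_k$ have been chosen, and put $a^k_j=\tL_j(g_k,B_k,\delta_k)$. Take a multiple $T_k\ge n$ of $k!$ so large that
$$|\tL^{T_k}_j(g_k,B_k,\delta_k)-a^k_j|<\eta_k,\qquad 2C_{\delta_{k+1}}/T_k<\eta_k .$$
Lemma \ref{l.imitate} gives an ergodic $g_{k+1}$, as $C^0$ close to $g_k$ as we wish, with
\begin{equation}\label{e.step}
|\Lambda^{T_k}_j(g_{k+1})-a^k_j|<2\eta_k .
\end{equation}
For $k=0$ we have $d_1(g_1,g_0)<C_1K\delta$, and we also require $\Lambda_j^n(g_1)<a^0_j+2\eta$. For $k\ge1$ we have $d_1(g_{k+1},g_k)<2C_1K\delta_k$. Choose $B_{k+1}$ by Lemma \ref{l.section}(d) applied to $g_{k+1},T_k,\eta_k$. Part (b) of that lemma gives $|a_j^{k+1}-a_j^k|<4\eta_k$.

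Take the $C^0$ distances summable, with sum less than $\beta$. Then $g_k$ converges to some $G\in\Diff^1_\omega(M)$ with the required distance bounds. If the $C^0$ distances after the first step are small enough, Remark \ref{r.finite} gives
$$\Lambda_j(G)\le\Lambda^n_j(G)<a^0_j+3\eta.$$
On the other hand, any integer $N\ge1$ divides $T_k$ for large $k$. Subadditivity and \eqref{e.step} then give
$$\Lambda^N_j(g_{k+1})\ge\Lambda^{T_k}_j(g_{k+1})\ge a^0_j-8\eta.$$
Letting $k\to\infty$ and then $N\to\infty$, we get $\Lambda_j(G)\ge a^0_j-8\eta$.

It remains to arrange ergodicity. Let $(\phi_i)$ be dense among continuous functions of mean zero. For $k\ge1$ the map $g_k$ is ergodic, so there is $N_k$ with
$$\Big\|\frac1{N_k}\sum_{0\le t<N_k}\phi_i\circ g_k^t\Big\|_{L^2}<\frac1k\qquad\text{for }i\le k.$$
This condition is $C^0$ open, so we can take all later $C^0$ distances small enough that it holds for $G$. The projection of $\phi_i$ onto the $G$-invariant functions has norm at most that of any Birkhoff average of $\phi_i$. It is therefore zero, and $G$ is ergodic.
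\end{proof}

\begin{Cor}\label{c.real}
Let $\|Dg\|<K$, $T\ge1$ and $\beta>0$. There is an ergodic $G$ with simple spectrum such that $d_0(G,g)<\beta$, $d_1(G,g)\le3C_1K\delta$ and $|\Lambda_j(G)-\Lambda^T_j(g)|\le5C_\delta/T$.
\end{Cor}

\begin{proof}
Approximate $g$ by an ergodic map, using the continuity of $\Lambda_j^T$. Then apply Lemma \ref{l.section}(d) and Proposition \ref{p.real}.
\end{proof}

\subsection{Lowering one partial sum}

We measure the failure of domination on finite orbit segments.

\begin{Def}
Let $0<\eps<1$. A pair $(y,n)$, with $y\in M$ and $n\ge1$, is an $\eps$-witness of index $p$ for $g$ if
$$\frac{\sigma_p}{\sigma_{p+1}}(Dg^n(y))<\frac{\eps^3}{4}\Big(1+\frac{\eps^2}{4}\Big)^{n-1}.$$
\end{Def}

This is an open condition on $(g,y)$. By Lemma \ref{l.BG}, if $p\notin I(g)$ then such witnesses exist for every $\eps$.

The first step of the next proof is Ma\~n\'e's exchange of directions \cite{Ma}, as used in \cite{BV}. The second step ensures that only one exterior power is affected.

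\begin{Lem}\label{l.exchange}
Let $g$ be ergodic with simple spectrum $\lambda$, and put $\Gamma=\lambda_p-\lambda_{p+1}$. Let $y$ be an Oseledets regular point with spectrum $\lambda$, and let $(y,n)$ be an $\eps$-witness of index $p$. Put $y_i=g^iy$. There are $\Theta_i\in SL(T_{y_i}M)$, $0\le i\le n$, with $\|\Theta_i-\Id\|<2\eps$, such that the maps
$$H=Dg(y_n)\Theta_n\cdots Dg(y_0)\Theta_0,\quad A^-=Dg^N(y_{-N}),\quad A^+=Dg^N(y_{n+1})$$
satisfy, as $N\to\infty$,
\begin{equation}\label{e.cancel}
\ell_j(A^+HA^-)-\ell_j(A^+)-\ell_j(A^-)=-N\Gamma\,1_{j=p}+o(N).
\end{equation}
In particular $\Delta_p(A^+HA^-)=o(N)$.
\end{Lem}

\begin{proof}
Let $E_j\subset T_yM$ be the sum of the first $j$ Oseledets lines. Let $F_j\subset T_{y_{n+1}}M$ be the sum of the last $d-j$.

{\em Step 1. We obtain $HE_p\cap F_p\ne\{0\}$ with $\|\Theta_i-\Id\|\le\eps$.}
Let $E^i,F^i\subset T_{y_i}M$ be the iterates of $E_p,F_p$ under $Dg$. Suppose that for some $0\le i\le n$ they contain unit vectors at distance at most $\eps$. Then one rotation $\Theta_i$ suffices.

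Otherwise the projections associated with $E^i\oplus F^i$ have norm at most $2/\eps$. By the minimax principle there are unit vectors $v\in E^0$, $w\in F^0$ with
$$\frac{\|Dg^nv\|}{\|Dg^nw\|}\le\frac{\sigma_p}{\sigma_{p+1}}(Dg^n(y)).$$
Let $\pi$ be the projection onto $E^0$ along $F^0$, and put $\Theta_0u=u+\frac{\eps^2}2\langle v,\pi u\rangle w$. For $0<i<n$, let $\Theta_i$ be multiplication by $e^{-t(d-p)}$ on $E^i$ and by $e^{tp}$ on $F^i$, where $e^{td}=1+\eps^2/4$. These maps have determinant one and lie within $\eps$ of the identity. At time $n$ the image of $v$ is $u_E+u_F\in E^n\oplus F^n$, with
$$\frac{\|u_E\|}{\|u_F\|}\le\frac2{\eps^2}\Big(1+\frac{\eps^2}4\Big)^{1-n}\frac{\sigma_p}{\sigma_{p+1}}(Dg^n(y))<\frac\eps2 .$$
A rotation $\Theta_n$ within $\eps$ of the identity sends this vector into $F^n$.

{\em Step 2. We obtain in addition $HE_j\cap F_j=\{0\}$ for $j\ne p$.}
After an arbitrarily small change of $H$, we have $Hv'=w'$ for some $v'\in E_p\setminus E_{p-1}$ and $w'\in F_p\setminus F_{p+1}$. On the affine space of linear maps sending $v'$ to $w'$, each required transversality is the nonvanishing of a polynomial.

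None of these polynomials is identically zero. To see this, choose bases with $E_j=\langle u_1,\dots,u_j\rangle$, $u_p=v'$, and $F_j=\langle w_{j+1},\dots,w_d\rangle$, $w_{p+1}=w'$. The map sending $u_p$ to $w_{p+1}$, $u_{p+1}$ to $w_p$, and every other $u_i$ to $w_i$ has all the transversalities. Hence another arbitrarily small change of $H$ achieves them. We restore the determinant by a scalar close to one, and absorb the changes into $\Theta_0$.

{\em Step 3. We compute the norms.}
Use bases of unit vectors on the Oseledets lines. Their distortion along the orbit is subexponential. In these bases $A^\pm$ are diagonal, with entries of modulus $e^{N\lambda_i+o(N)}$. For $j\ne p$ the leading principal $j\times j$ minor of $H$ is nonzero, so $\ell_j(A^+HA^-)=2N\hat\lambda_j+o(N)$. For $j=p$ this minor vanishes, so
$$\ell_p(A^+HA^-)\le N(2\hat\lambda_p-\Gamma)+o(N).$$
The reverse inequality follows from $\Delta_p\ge0$, because $\hat\lambda_{p-1}+\hat\lambda_{p+1}=2\hat\lambda_p-\Gamma$.
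\end{proof}

To realize the $\Theta_i$ we use the usual conservative form of Franks' lemma; compare \cite[Section 7]{BDP}.

\begin{Lem}\label{l.franks}
There are constants $C_2,c_0,\eps_0>0$ with the following property. Let $\eps\le\eps_0$ and $\Theta\in SL(T_yM)$ with $\|\Theta-\Id\|<2\eps$. For all small $r$ there is a smooth conservative diffeomorphism $h$, supported in $B(y,r)$, such that $h(y)=y$, $Dh(y)=\Theta$, $d_1(h,\mathrm{id})\le C_2\eps$, and $h$ is affine on $B(y,c_0r)$ in one of the fixed charts.
\end{Lem}

\begin{proof}
In a chart, with $y$ translated to the origin, write $\Theta=\exp b$ with $\mathrm{tr}\,b=0$ and $\|b\|=O(\eps)$. The contraction of the volume form with the field $z\mapsto bz$ is closed, and it has a quadratic primitive depending linearly on $b$. Cut off this primitive at a scale comparable to $r$. We obtain a divergence free field with derivative $O(\eps)$, equal to $bz$ on a ball of comparable radius. Take its time-one map.
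\end{proof}

Put $C_3=C_2+3$, and decrease $\eps_0$ so that $C_3\eps_0\le1/2$. The following is a quantitative form of the main theorem.

\begin{Prop}\label{p.lower}
Let $\eps\le\eps_0$, $I\subset\{1,\dots,d-1\}$ and $K=2\|Df\|$. Suppose that $f$ has an $\eps$-witness of every index outside $I$. Let $\xi\in\mathcal W$ satisfy $\hat\xi_j\le\Lambda_j(f)$, with equality for $j\in I$. Then for every $\beta>0$ there is an ergodic $g$ with simple spectrum such that
$$d_0(g,f)<\beta,\qquad d_1(g,f)<C_3K\eps,\qquad |L(g)-\xi|<\beta,$$
and $g$ has an $\eps$-witness of every index outside $I$.
\end{Prop}

\begin{proof}
Let $\mathcal N(\beta)$ be the set of $g\in\Diff^1_\omega(M)$ with
$$d_0(g,f)<\beta,\qquad d_1(g,f)<C_3K\eps,\qquad\int\|Dg-Df\|\,d\omega<\beta .$$
These maps satisfy $\|Dg\|<K$ and $\|Dg^{-1}\|<K^d$. The integral condition will let us perturb many times without adding up the $C^1$ sizes. Consider the compact set
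$$\Sigma=\bigcap_{\beta>0}\overline{\{L(g):g\in\mathcal N(\beta)\text{ is ergodic with simple spectrum}\}}.$$
By Corollary \ref{c.real}, with $\delta$ small and then $T$ large, $L(f)\in\Sigma$.

\medskip
{\bf Claim.} {\em For each index $p\notin I$ there is $t_0>0$ such that $\lambda\in\Sigma$ and $0<t\le t_0$ imply $\lambda-t(\lambda_p-\lambda_{p+1})(e_p-e_{p+1})\in\Sigma$.}
\medskip

{\em Step 1. A definite proportion of witnesses survives.}
Let $(x_0,n)$ be an $\eps$-witness of index $p$ for $f$. Choose a small open neighborhood $W$ of $x_0$ and a small $\gamma\in(0,K\eps)$. For $g\in\mathcal N(\beta)$ put
$$W_g=\{y\in W:\|Dg(g^iy)-Df(g^iy)\|<\gamma\text{ for }0\le i\le n\}.$$
If $\beta$ is small, then $(y,n)$ is an $\eps$-witness of index $p$ for $g$ at every point $y$ of the open set $W_g$. Moreover,
$$\omega(W_g)\ge\omega(W)-(n+1)\beta/\gamma>\omega(W)/2.$$

Fix such a $g$, ergodic with simple spectrum, and put $\Gamma=L_p(g)-L_{p+1}(g)$. Fix $0<\theta\le\omega(W)/20$ and $\zeta>0$. Choose $\delta$ so small that
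\begin{equation}\label{e.room}
2C_1K\delta<\min\{\beta,\ K\eps,\ C_3K\eps-d_1(g,f)\}.
\end{equation}
The integer $N$ below is chosen after all these data.

{\em Step 2. The perturbation.}
Let $\mathcal Z_N$ be the set of $y\in W_g$ for which there are $\Theta_i\in SL(T_{g^iy}M)$, with $\|\Theta_i-\Id\|<2\eps$, such that the error in \eqref{e.cancel} has modulus less than $\zeta N$ for every $j$. This set is open. By Lemma \ref{l.exchange} and Fatou's lemma, $\omega(\mathcal Z_N)>\omega(W)/3$ for large $N$.

Take a subset of $\mathcal Z_N$ whose iterates of orders $-N,\dots,N+n+1$ are disjoint, and which is maximal modulo null sets with this property. Since $g$ is aperiodic, its measure is at least
$$\frac{\omega(\mathcal Z_N)}{4N+2n+3}>\frac\theta N .$$
Pass to a compact subset of nearly the same measure, and then to a small open neighborhood of it in $\mathcal Z_N$. By Vitali's theorem we obtain a finite union $Y\subset\mathcal Z_N$ of disjoint closed balls such that $\omega(Y)=\theta/N$ and the sets $g^iY$, $-N\le i\le N+n+1$, are disjoint. Each radius can be taken as small as we wish in terms of the center.

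Let $D$ be one of these balls, with center $y$ and radius $r$, and let $\Theta_i$ be the maps associated with $y$. For $0\le i\le n$, realize $\Theta_i$ by Lemma \ref{l.franks} in the ball $B(g^iy,K^{-dn}r)\subset g^iD$. Let $h$ be the composition of all these maps over all the balls; their supports are disjoint. Put $g'=g\circ h$. Then $g'$ maps each level of the tower, except the last, onto the next one. It equals $g$ outside the levels $0,\dots,n$.

On these levels $\|Dg-Df\|<K\eps$. For small radii we therefore have $\|Dg'-Df\|\le(C_2+2)K\eps$ there. Their total measure is $(n+1)\theta/N$. Thus, for large $N$ and small radii,
\begin{equation}\label{e.gprime}
g'\in\mathcal N(2\beta),\qquad d_1(g',f)\le\max\{d_1(g,f),(C_3-1)K\eps\}.
\end{equation}

Put $c=c_0K^{-dn}K^{-n}$. If $z\in B(y,cr)$, the first $n+1$ points of its $g'$-orbit lie in the balls where $h$ is affine. Hence $Dg'^{\,n+1}(z)\to H$ as $r\to0$, uniformly in $z$. For small $r$, the error in \eqref{e.cancel} is then still less than $\zeta N$ for the three maps
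\begin{equation}\label{e.three}
A^-=Dg^N(g^{-N}z),\qquad H=Dg'^{\,n+1}(z),\qquad A^+=Dg^N(g'^{\,n+1}z).
\end{equation}
So this holds on a set $Y_0\subset Y$ of measure $\kappa\,\omega(Y)$, where $\kappa\in(0,1)$ depends only on $M,K,n$.

{\em Step 3. The choice of the cuts.}
The set
$$B_0=g^{-N}Y\cup Y\cup g^{n+1}Y\cup g^{N+n+1}Y$$
is a section for $g$ by ergodicity. It is also a section for $g'$, with the same return times, since the two maps agree outside the tower. The derivatives of the return maps differ only on $Y$. As $\omega(B_0)=4\theta/N$, Lemma \ref{l.section}(a) gives
$$S_j(g',B_0)=S_j(g,B_0)+O(1/N)=\Lambda_j(g)+o(1)\qquad(N\to\infty).$$
Now remove the cuts at the points where we want the cancellation to take place:
$$B=B_0\setminus(Y_0\cup g'^{\,n+1}Y_0).$$
This is still a section for $g'$. For each $z\in Y_0$, the three return segments in \eqref{e.three} are merged into one, and no other segment changes. Since $g'$ preserves volume,
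\begin{align*}
S_j(g',B)-S_j(g',B_0)&=\int_{Y_0}\big[\ell_j(A^+HA^-)-\ell_j(A^+)-\ell_j(H)-\ell_j(A^-)\big]d\omega\\
&=-\kappa\theta\Gamma\,1_{j=p}+O(\zeta)+O(1/N).
\end{align*}
Apply Proposition \ref{p.real} to $g',B,\delta,\beta$. By \eqref{e.room} and \eqref{e.gprime}, the resulting map $G$ lies in $\mathcal N(3\beta)$. It is ergodic with simple spectrum. Since $C_\delta\,\omega(B)\to0$ as $N\to\infty$,
$$\Lambda_j(G)=\Lambda_j(g)-\kappa\theta\Gamma\,1_{j=p}+O(\zeta)+o(1).$$
Here $\zeta$ and $\beta$ are arbitrarily small, and $L(g)$ can be taken arbitrarily close to $\lambda$. This proves the Claim with $t_0=\kappa\,\omega(W)/20$.

{\em Step 4. Reaching $\xi$.}
Consider the elements $\lambda\in\Sigma$ such that $\hat\lambda_j\ge\hat\xi_j$ for all $j$, with equality on $I$. They form a compact set containing $L(f)$. Choose one that minimizes $\sum_j\hat\lambda_j$, and put $u_j=\hat\lambda_j-\hat\xi_j$, with $u_0=u_d=0$.

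Suppose $\max u_j>0$, and let $p$ be the largest index where the maximum is attained. Then $0<p<d$, $p\notin I$, and
$$\lambda_p-\lambda_{p+1}=(\xi_p-\xi_{p+1})+(2u_p-u_{p-1}-u_{p+1})>0.$$
The Claim with small $t$ decreases $\hat\lambda_p$ slightly and leaves the other partial sums unchanged. This contradicts minimality. Hence $\xi=\lambda\in\Sigma$. The assertion about witnesses follows from Step 1.
\end{proof}

\bigskip
{\bf Proof of Theorem \ref{t.main}.}
Clearly (ii) implies (i). Assume (i). Then $\xi\in\mathcal W$, and $\hat\xi_j\le\Lambda_j(f)$ by upper semicontinuity. If $p\in I(f)$, the dominated splitting $E\oplus F$ of index $p$ persists and varies continuously \cite[Appendix B]{BDV}. Thus $\Lambda_p(g)=\int\log|\det Dg|_{E_g}|\,d\omega$ is continuous near $f$, and $\hat\xi_p=\Lambda_p(f)$. This proves (iii).

Assume (iii). By Lemma \ref{l.BG}, Proposition \ref{p.lower} applies with $I=I(f)$ for every small $\eps$. Letting $\eps$ and $\beta$ tend to zero gives (ii).\qed

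\bigskip
{\bf Proof of Corollary \ref{c.cont}.}
Since $L$ is locally bounded, it is continuous at $f$ exactly when $\mathcal P(f)=\{L(f)\}$. Averaging $L(f)$ over each block gives a point of $\mathcal P(f)$, so continuity forces $L(f)$ to be constant on blocks. Conversely, in that case the concavity of $j\mapsto\hat\xi_j$ gives $\hat\xi_j\ge\Lambda_j(f)$ for every $\xi\in\mathcal P(f)$, and so $\xi=L(f)$. Finally, $L_p(f)=L_{p+1}(f)$ holds if and only if the two exponents agree almost everywhere.\qed

\section{Examples and proofs of Theorems \ref{t.exact} and \ref{t.dense}}

\subsection{The examples}

{\bf Example 1.} Let $f$ be an area preserving surface diffeomorphism which is not Anosov. Then $I(f)=\emptyset$, and
$$\mathcal P(f)=\{(t,-t):0\le t\le L_1(f)\}.$$
The Ma\~n\'e--Bochi theorem \cite{B} concerns the endpoint $t=0$. By Theorem \ref{t.exact}, each $t\in[0,L_1(f))$ is the exact top exponent of ergodic maps arbitrarily close to $f$.

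\medskip
{\bf Example 2.} Let $A$ be the Anosov automorphism of $\mathbb T^3$ studied in \cite{LSY}, whose contracting eigenvalues are not real. Near $A$ one has $I(f)=\{1\}$, and it is shown there that $\lambda_2=\lambda_3$ on a residual set. By Theorem \ref{t.main}, a dense set of maps $f$ near $A$ have $L_2(f)>L_3(f)$. By Theorem \ref{t.exact}, every number in $[0,L_2(f)-L_3(f))$ is the gap $\lambda_2-\lambda_3$ of ergodic maps arbitrarily close to such an $f$.

\medskip
{\bf Example 3.} Zero exponents can also be kept, with any multiplicity allowed by the zero sum. For instance, every neighborhood of the identity of a four-manifold contains ergodic maps with spectrum $(t,0,0,-t)$ for all small $t>0$.

\subsection{The proof of Theorem \ref{t.exact}}

We apply Proposition \ref{p.lower} infinitely many times. For the process to converge, each step must create better witnesses for the next one.

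Put $I=I(f)$, and let $\mathcal V\subset\mathcal U$ be a small closed ball about $f$. For $g\in\mathcal V$, let $\xi(g)$ be the vector which differs from $\xi$ by a constant on each block and has the same block sums as $L(g)$. If $\mathcal V$ is small, $\xi(g)$ depends continuously on $g$. For $p\in I$, domination and $\xi\in\mathcal P(f)$ give
$$\xi_p\ge L_p(f)>L_{p+1}(f)\ge\xi_{p+1}.$$
So we may also assume that $\xi(g)\in\mathcal W$ on $\mathcal V$. When $I=\emptyset$ we simply have $\xi(g)=\xi$, and $\mathcal V$ does not depend on $\xi$.

Call $g\in\mathcal V$ {\em $\eps$-admissible} if, for every index $p\notin I$, it has an $\eps$-witness of index $p$ and $\Lambda_p(g)>\hat\xi_p(g)$.

\begin{Lem}\label{l.step}
There is $C$, depending only on $M$ and $\mathcal V$, with the following property. Let $g$ be $\eps$-admissible, with $\eps\le\eps_0$. Let $\beta,\eta>0$, and suppose that $\mathcal V$ contains the ball of radius $\beta+C\eps$ about $g$. Then there is $n$ such that, for every $\eps'\in(0,1)$, some ergodic $\eps'$-admissible $g'$ satisfies
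$$d_0(g',g)<\beta,\qquad d_1(g',g)<C\eps,\qquad \Lambda^n_j(g')<\hat\xi_j(g')+\eta .$$
\end{Lem}

\begin{proof}
Apply Proposition \ref{p.lower} to $g$ and the vector $(1-t)\xi(g)+tL(g)$, with $t>0$ small and sufficiently high accuracy. We obtain an ergodic $g_1$ with simple spectrum which is $\eps$-admissible and satisfies
$$d_0(g_1,g)<\beta/3,\qquad d_1(g_1,g)=O(\eps),\qquad \Lambda_j(g_1)<\hat\xi_j(g_1)+\eta/2.$$
Fix $n$ with $\Lambda^n_j(g_1)<\hat\xi_j(g_1)+\eta/2$.

Now let $\eps'$ be given. For each index $p\notin I$ choose an $\eps$-witness $(y^p,n_p)$ for $g_1$. Since witnesses form open sets, we can take the $y^p$ on distinct nonperiodic orbits to which Lemma \ref{l.exchange} applies. That lemma gives maps $\Theta_i$ with $\Delta_p(A^+HA^-)=o(N)$. Fix $N$ so large that, for each $p$,
\begin{equation}\label{e.new}
\frac{\sigma_p}{\sigma_{p+1}}(A^+HA^-)<\frac12\cdot\frac{\eps'^3}4\Big(1+\frac{\eps'^2}4\Big)^{2N+n_p}.
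\end{equation}
Realize all the $\Theta_i$ by Lemma \ref{l.franks} in balls of radius $r$, and call the resulting perturbation $g_2$. For small $r$ we have $d_1(g_2,g_1)=O(\eps)$, and $A^+HA^-$ is the derivative of $g_2^{2N+n_p+1}$ at $g_1^{-N}y^p$. Also $\Lambda^T_j(g_2)\to\Lambda^T_j(g_1)$ as $r\to0$, for each fixed $T$.

Let $g'$ be given by Corollary \ref{c.real} applied to $g_2$, with the parameters chosen in the following order.
\begin{enumerate}
\item Choose $\delta<\eps$ small enough to apply Remark \ref{r.finite} to the lengths $n$ and $2N+n_p+1$. This choice does not depend on $r$.
\item Choose $T$ so large that $C_\delta/T$ and $\Lambda^T_j(g_1)-\Lambda_j(g_1)$ are small.
\item Choose $r$ small, and finally the $C^0$ distance from $g'$ to $g_2$.
\end{enumerate}
By \eqref{e.new}, $g'$ has the required $\eps'$-witnesses. The numbers $\Lambda_j(g')$ and $\Lambda^n_j(g')$ are as close as we wish to those of $g_1$. The same holds for $\xi(g')$, which is determined by the block sums. Hence the strict inequalities for $g_1$ pass to $g'$.
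\end{proof}

{\bf Proof of Theorem \ref{t.exact}.}
Fix $\eps_1>0$ so small that $2C\eps_1$ is less than a third of the radius of $\mathcal V$, and $\eps_1\le\eps_0$. In case (a), $g_1=f$ is $\eps_1$-admissible. In case (b), use Theorem \ref{t.main} to choose an ergodic $g_1$ with simple spectrum, very close to $f$, which has $\eps_1$-witnesses of all indices. Then $\Lambda_p(g_1)>0$ for $0<p<d$, so $g_1$ is $\eps_1$-admissible for every small $\xi\in\mathcal W$.

Given an $\eps_k$-admissible $g_k$, apply Lemma \ref{l.step} with $\eta=1/k$ and a small $\beta_k$. Let $n_k$ be the resulting integer. Let $\gamma_k$ be given by Remark \ref{r.finite} for $n_k$, the accuracy $1/k$, and a bound for the derivatives on $\mathcal V$. Choose $\eps_{k+1}\le\eps_k/2$ with $2C\eps_{k+1}<\gamma_k$. The lemma then provides an ergodic $\eps_{k+1}$-admissible $g_{k+1}$.

If the $\beta_k$ decrease fast enough, the sequence stays in the interior of $\mathcal V$ and converges to some $G\in\mathcal V$. As in the proof of Proposition \ref{p.real}, we can also arrange that $G$ is ergodic. Since $d_1(G,g_{k+1})<\gamma_k$, Remark \ref{r.finite} gives, when the later $\beta_i$ are small enough,
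$$\Lambda_j(G)\le\Lambda^{n_k}_j(G)<\hat\xi_j(g_{k+1})+2/k.$$
Thus $\Lambda_j(G)\le\hat\xi_j(G)$. On the other hand, upper semicontinuity and admissibility give
$$\Lambda_j(G)\ge\limsup_k\Lambda_j(g_k)\ge\hat\xi_j(G).$$
Therefore $L(G)=\xi(G)$.\qed

\subsection{The proof of Theorem \ref{t.dense}}

\begin{Lem}[Theorem 2 in \cite{BB}]\label{l.BB}
Let $f\in\Diff^1_\omega(M)$ have a dominated splitting $E^1\oplus\dots\oplus E^k$ with $k>1$. Arbitrarily close to $f$ there is $g\in\Diff^1_\omega(M)$ such that $\int\log|\det Dg|_{E^i_g}|\,d\omega\ne0$ for every $i$.
\end{Lem}

{\bf Proof of Theorem \ref{t.dense}.}
Let $\mathcal U$ be a nonempty open set. As in \cite{LSY}, choose $f\in\mathcal U$ for which $I(f)$ has the largest cardinality. Since domination is open, $I(g)=I(f)=:I$ for all $g$ near $f$. By Lemma \ref{l.BB} and continuity of the block sums, there is a nonempty open set $\mathcal V\subset\mathcal U$ on which $I(g)=I$ and $L_p(g)\ne0$ whenever $\{p\}$ is a block.

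By Theorem \ref{t.main}, $\mathcal V$ contains an ergodic $g$ with simple spectrum $\lambda$. If no entry of $\lambda$ vanishes, we are done. Suppose $\lambda_p=0$. Then $1<p<d$, and $\{p\}$ is not a block, so some $q\in\{p-1,p\}$ lies outside $I$. For small $t>0$ the vector $\lambda-t(e_q-e_{q+1})$ belongs to $\mathcal P(g)$ and has distinct nonzero entries. Theorem \ref{t.main}, applied to $g$, gives ergodic elements of $\mathcal V$ whose spectra are arbitrarily close to this vector.\qed

\end{document}
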